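\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Rk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\T}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\newcommand{\pr}{\noindent{\bf Proof. }}
\newcommand{\CQFD}{\hfill$\square$\medskip}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\title{Smoothing by a force term in scalar conservation laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider bounded entropy solutions of a multidimensional scalar conservation law with a smooth, nowhere vanishing force. Under the non degeneracy condition of order $\gamma$ of Berthelin and Junca, they belong to $W^{s,1}$ locally for all $s<2/\gamma$. Without force, $1/(\gamma-1)$ cannot be exceeded, so the force has a smoothing effect of its own. We find the optimal space-time exponent in every $L^p$, $0<p<\infty$, and we show that solutions are H\"older continuous of every order less than one at almost every point. An example shows that $BV$ regularity fails in dimension three and higher.
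\end{abstract}

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
Une force r\'eguli\`ere qui ne s'annule pas am\'eliore la r\'egularit\'e des solutions entropiques born\'ees d'une loi de conservation scalaire multidimensionnelle. Nous d\'eterminons l'exposant optimal en espace-temps dans tous les $L^p$. Dans $L^1$, il vaut $2/\gamma$, alors qu'il ne peut d\'epasser $1/(\gamma-1)$ en l'absence de force.
\end{abstract}

\tableofcontents

\section{Introduction}

One of the main uses of averaging lemmas is to measure the smoothing effect in the equation
\begin{equation}\label{law}
\partial_tu+\dv_xA(u)=F(t,x,u),\qquad 0<t<T,\quad x\in\R^N.
\end{equation}
Set $a=A'$. By the kinetic formulation \cite{LPT}, a bounded function $u$ is an entropy solution when $\chi=\one_{v<u(t,x)}$ satisfies a transport equation with a force term,
\begin{equation}\label{kin0}
\partial_t\chi+a(v)\cdot\nabla_x\chi+F\,\partial_v\chi=\partial_vm,
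\end{equation}
where $m$ is a nonnegative measure with bounded support in $v$. We assume throughout that $a\in C^\infty(\R,\R^N)$ and that, for some integer $\gamma$,
$$
\sum_{k=1}^{\gamma-1}|a^{(k)}(v)\cdot\xi|>0\quad\mbox{for all }v\in\R,\ \xi\in S^{N-1}.\eqno(\gamma ND)
$$
This forces $\gamma\ge N+1$. The Burgers flux $A(v)=(v^2,\dots,v^{N+1})$ has $\gamma=N+1$. The classical non degeneracy condition holds with exponent $\alpha=1/(\gamma-1)$, so free transport gives $\alpha/2$ derivatives in $L^2$ to velocity averages. A force gives more.

\medskip\noindent{\bf Theorem [Berthelin, Junca \cite{BJ}].}
{\it Assume $(\gamma ND)$ and let $F\ne0$ be constant. If $f$ and $\partial_tf+a(v)\cdot\nabla_xf+F\partial_vf$ are in $L^2(\R^{N+2})$, then $\int f\psi\,dv\in H^{1/\gamma}(\R^{N+1})$ for all $\psi\in C^1_c(\R)$.}

\medskip
We ask whether the nonlinear equation benefits from the force too. When $F=0$, Lions, Perthame and Tadmor \cite{LPT} obtained $W^{s,1}_{loc}$ regularity for $s<\alpha/(2+\alpha)$ and conjectured it for $s<\alpha$. Tadmor and Tao \cite{TT} reached $\alpha/(1+2\alpha)$ under an additional condition on $a'$. Junca \cite{Ju} proved that no uniform bound holds for $s>\alpha$. In the regularity results with a force that we know of, such as \cite{GL,ACCM}, the force is a right-hand side and brings no gain. The closest indication of a gain is in \cite{CHJ}, where a nonconstant background is shown to obstruct the propagation of high frequency waves.

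We show that the force takes the solution beyond the exponent $\alpha$, and we find by how much. Let $\osc_hu(t,x)$ be the essential oscillation of $u$ on the part of the space-time ball of center $(t,x)$ and radius $h$ which lies in $(0,T)\times\R^N$. Set
$$
\zeta(p)=\min\Big(p,\ \frac{1+p}{\gamma},\ 1\Big),\qquad 0<p<\infty .
$$

\begin{Th}[Smoothing by a force]\label{main}
Assume $(\gamma ND)$, and let $F\in C^\infty([0,T]\times\R^N\times\R)$ be nowhere zero. Let $u$ be a bounded entropy solution of \eqref{law} and $B$ a ball of $\R^N$. For all $p>0$ and $\zeta<\zeta(p)$,
\begin{equation}\label{est}
\int_0^T\!\!\int_B(\osc_hu)^p\,dx\,dt\le Ch^{\zeta},\qquad0<h\le1,
\end{equation}
where $C$ depends on $u$ only through a bound for $\|u\|_\infty$. In particular:
\begin{enumerate}
\item $u\in W^{s,p}((0,T)\times B)$ for $p\ge1$ and $s<\zeta(p)/p$. For $p=1$ this is $s<2/\gamma$.
\item At almost every $(t,x)$, $\osc_hu(t,x)=O(h^s)$ for all $s<1$.
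\end{enumerate}
\end{Th}

\begin{Th}[Optimality]\label{opt}
Let $F\ne0$ be constant and let $\gamma$ be the least integer satisfying $(\gamma ND)$. Then, for every $p>0$, the uniform estimate \eqref{est} fails when $\zeta>\zeta(p)$.
\end{Th}

\begin{Rk}
We have $2/\gamma>\alpha$ as soon as $\gamma\ge3$, hence in every dimension $N\ge2$. For the Burgers flux we get $2/(N+1)$, against at most $1/N$ without force. For $p\le\alpha$ the force gives a full derivative, up to an arbitrarily small loss, in every dimension.
\end{Rk}

The second conclusion of Theorem \ref{main} might suggest that the force restores the one-dimensional $BV$ smoothing. This is not so.

\begin{Th}[No $BV$ smoothing]\label{noBV}
Let $A$ be the Burgers flux, $N\ge3$, $F=1$, and let $k$ be the largest even integer with $k\le N+1$. There are $T>0$ and a bounded entropy solution such that $u(t)\notin W^{s,1}_{loc}(\R^N)$ for all $t\in(0,T)$ and $s>3/k$.
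\end{Th}

\begin{Rk}
Two questions are left open. One is the endpoint $\zeta=\zeta(p)$. The other is the best exponent away from $t=0$ when $\alpha<p<1/\alpha$, since in this range the examples of Theorem \ref{opt} live in an initial layer. For the Burgers flux, $N\ge3$ and $p=1$, that exponent lies between $2/(N+1)$ and $3/k$.
\end{Rk}

Let us explain the exponent. During a time $\ell$, the force moves the state by about $\ell$. Characteristics whose states differ by $\eps$ then spread over a box of smallest width
$$h=\ell\eps(\ell+\eps)^{\gamma-2}.$$
We prove that, outside a set of measure about $\ell$, the solution stays within $\eps$ of its characteristic on such a box. The three terms of $\zeta(p)$ are the values of $\eps^p\ell$ for $\ell=1$, $\ell=\eps$ and $\eps=1$.

The proof is an induction on the dimension. By $L^1$ contraction, on most boxes the solution and its translates in the thinnest direction almost do not cancel each other. When they do not cancel at all, the quantiles of these translates are again entropy solutions. The quantiles are $BV$ in that direction, which removes one dimension.

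Several tools are borrowed. The boxes are of the type of \cite{NSW}, and for $F=0$ they express the scaling used in \cite{COW,Si}. The De Giorgi argument of Lemma \ref{comp} is adapted from Silvestre \cite{Si}. The description of an ordered family of solutions by one monotone kinetic function is due to Brenier \cite{Br}.

The paper is organized as follows. Section 2 introduces a normalized equation and its compactness properties. Section 3 sets up the iteration over scales. Section 4 treats polynomial models and contains the main argument. We prove Theorem \ref{main} in Section 5, and Theorems \ref{opt} and \ref{noBV} in Section 6.

\section{The normalized equation}

\subsection{Notations and changes of variables}

Let $n\ge1$, $U=(-1,1)^{1+n}$ and $X=(t,x)$, and let $d(X)$ be the distance to $\partial U$. We will eventually take $n=\gamma-1$. A {\it datum} consists of a number $\theta\in[0,1]$ and of smooth functions $g:\R\to\R^n$, $P:\R\to\R$, $G:\R^{n+2}\to\R$ such that $P'>0$ and the matrix
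$$M(q)=\big(g(q),g'(q),\dots,g^{(n-1)}(q)\big)$$
is invertible for all $q$. Data carry the $C^\infty_{loc}$ topology. We set
\begin{gather*}
q(t,v)=\theta v+(1-\theta)P(t),\qquad b(t,v)=\int_0^vg(q(t,k))\,dk,\\
\T=\partial_t+b\cdot\nabla_x,\qquad Z=[\partial_v,\T]=g(q)\cdot\nabla_x .
\end{gather*}
A {\it solution} is a datum together with a measurable $u:U\to[-1,1]$ such that $\chi=\one_{v<u}$ satisfies
\begin{equation}\label{kin}
\T\chi+G\,\partial_v\chi=\partial_vm\quad\mbox{in }U\times\R,
\end{equation}
for a measure $m\ge0$ supported in $|v|\le1$. Integration in $v$ shows that $m=m_k\,dk$, where, for $\psi\in C^\infty_c(U)$,
\begin{equation}\label{mk}
\langle m_k,\psi\rangle=\iint_{v>k}\chi\,\T\psi+\int_{u>k}G\psi
=\iint_{v<k}(1-\chi)\,\T\psi-\int_{u\le k}G\psi .
\end{equation}
Here $G=G(X,u)$. Thus, if $\psi$ is supported in $\Omega$,
\begin{equation}\label{mb}
|\langle m_k,\psi\rangle|\le C\|\psi\|_{C^1}\min\big(|\Omega\cap\{u>k\}|,\ |\Omega\cap\{u\le k\}|\big).
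\end{equation}

Take $X_0=(t_0,x_0)$, a smooth function $\bar v(t)$ and $\ell,\eps>0$. Define $\bar x$ by $\bar x'=b(t,\bar v)$, $\bar x(t_0)=x_0$. Set $q_0=q(t_0,\bar v(t_0))$ and
\begin{gather*}
\rho=\theta\eps+(1-\theta)\ell,\qquad D_\rho={\rm diag}(1,\rho,\dots,\rho^{n-1}),\\
\Psi(s,y)=\big(t,\ \bar x(t)+\ell\eps M(q_0)D_\rho\,y\big),\qquad t=t_0+\ell s .
\end{gather*}
The change of variables $X=\Psi(s,y)$, $v=\bar v(t)+\eps w$ turns $u$ into $\tilde u=(u-\bar v)\circ\Psi/\eps$. It preserves the form of \eqref{kin}, with
\begin{equation}\label{new}
\begin{gathered}
\tilde\theta=\frac{\theta\eps}\rho,\qquad
\tilde g=g_{q_0,\rho}:=D_\rho^{-1}M(q_0)^{-1}g(q_0+\rho\,\cdot),\qquad
\tilde G=\frac\ell\eps(G-\bar v'),\\
\tilde P(s)=\frac1\ell\Big(P(t)-P(t_0)+\frac{\theta}{1-\theta}\big(\bar v(t)-\bar v(t_0)\big)\Big).
\end{gathered}
\end{equation}
The last term is omitted when $\bar v$ is constant. We have $\tilde\T=\ell\T$ when $\bar v$ is constant, $\tilde Z=\ell\eps Z$, and $\tilde m=(\ell/\eps)m$ as densities. The composition of two such changes of variables is a third one, and the parameters $\ell,\eps,\rho$ multiply. This follows from $\tilde M=D_\rho^{-1}M(q_0)^{-1}M(q_0+\rho\,\cdot)D_\rho$.

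We call $Q=\Psi(U)$ the {\it box}, and we write $\lambda Q=\Psi(\lambda U)$. Two choices of $\bar v$ will be used constantly.
\begin{itemize}
\item The {\it column} $(X_0,\ell)$ has $\bar v=0$ and $\eps=1$. Its box is denoted by $R(X_0,\ell)$. It is {\it central} if $X_0=0$.
\item The {\it cell} $(z,\ell,\eps)$, where $z=(X_0,v_0)$, follows the characteristic $\bar v'=G(t,\bar x,\bar v)$, $\bar v(t_0)=v_0$. Its box is denoted by $Q(z,\ell,\eps)$. The cell {\it confines} $u$ if $|u-\bar v(t)|\le\eps$ a.e.\ on this box.
\end{itemize}
Boxes increase with $\ell$ and $\eps$, and $\lambda Q(z,\ell,\eps)\subset Q(z,\lambda\ell,\eps)$ for $\lambda\ge1$. The same holds for columns. By Taylor's formula,
\begin{equation}\label{taylor}
g_{q_0,\rho}\longrightarrow g_*\ \mbox{ as }\rho\to0,\qquad g_*(q)=\Big(1,q,\dots,\frac{q^{n-1}}{(n-1)!}\Big),
\end{equation}
and we set $g_{q_0,0}=g_*$. It follows that a compact set of data is contained in a compact set which is stable under rescaling by columns with box in $U$.

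{\it From now on, data range over such a set, and all constants may depend on it.} We fix a small $c_0>0$ such that, for $\ell\le c_0d(X_0)$, $\eps\le1$ and $|v_0|\le1$, every box lies within distance $d(X_0)/2$ of $X_0$. Rescaling by such a column, or by such a cell if it confines $u$, gives a solution.

\subsection{Compactness}

We first need some gain of regularity which is uniform as $\theta\to0$. It comes from H\"ormander's bracket condition \cite{Ho}.

\begin{Lemma}\label{hypo}
Let $f\in L^1$ be supported in $[-2,2]^{n+2}$, with $\T f=\partial_v\mu_1+\mu_0$. Suppose that
$E=\|f\|_1+\|\partial_vf\|+\|\mu_0\|+\|\mu_1\|$
is finite, where $\|\cdot\|$ is the total variation. For $0<r\le1$ there is a function $f_r$ such that
$$\|f-f_r\|_1\le CrE,\qquad\|f_r\|_{C^1}\le Cr^{-J}E,\qquad J=J(n).$$
Consequently $|\{f\ge1\}|\le CE^{1+1/J}$.
\end{Lemma}

\pr For $z=(X_0,v_0)$, let $\Phi_z(s,y,w)=(\Psi(s,y),v_0+rw)$, with $\bar v=v_0$, $\ell=r^2$ and $\eps=r$. Fix a smooth probability density $\varphi$ with compact support in $V=U\times(-1,1)$, and set $f_r(z)=\int(f\circ\Phi_z)\varphi$. The $C^1$ bound follows from $\rho\ge r^2$. Also $f_r\to f$ in $L^1$ as $r\to0$.

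We have $f_r(z)-f_{r/2}(z)=\int(f\circ\Phi_z)(\varphi-\varphi_1)$, where $\varphi_1$ is the image of $\varphi$ under a diagonal contraction with factors bounded below. Having mean zero, $\varphi-\varphi_1$ is the divergence of a smooth field with compact support in $V$.

In the new variables, $\T$, $\partial_v$ and their iterated brackets span $\R^{n+2}$, uniformly in $z$ and $r$. Indeed, bracketing $Z$ repeatedly with $\partial_v+\T$ applies $\partial_v+\partial_t$ to $g(q)$, and $(\partial_v+\partial_t)q>0$. All these fields $Y_j$ are divergence free, so $\varphi-\varphi_1=\sum Y_j\alpha_j$ with test functions $\alpha_j$. Expanding the brackets, we get
$$\varphi-\varphi_1=\tilde\T\alpha+\partial_w\beta,$$
with $\alpha,\beta$ bounded in $C^1_c(V)$. Integration by parts then bounds $|f_r(z)-f_{r/2}(z)|$ by $Cr$ times the mean of $|\partial_vf|+|\mu_0|+|\mu_1|$ over $\Phi_z(V)$. For fixed $(s,y,w)$, the map $z\mapsto\Phi_z(s,y,w)$ preserves Lebesgue measure. Hence $\|f_r-f_{r/2}\|_1\le CrE$, and we sum over the scales $2^{-i}r$.

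The last claim follows from $|\{f\ge1\}|\le E$ if $E$ is not small. Otherwise choose $r$ with $Cr^{-J}E=1/2$. \CQFD

\begin{Lemma}\label{comp}
The set of solutions is compact for the convergence of the data and the convergence of $u$ in $L^1(U)$. Suppose that $u_j\to u$ and that $k_-\le u\le k_+$ a.e.\ on an open set $\Omega$. Then, for $\eta>0$, $\Omega'\Subset\Omega$ and $j$ large, $k_--2\eta\le u_j\le k_++2\eta$ a.e.\ on $\Omega'$.
\end{Lemma}

\pr Compactness follows from \eqref{mb} and Lemma \ref{hypo}, applied to $\chi$ times a cutoff.

For the upper bound, take concentric balls $B_i\Subset\Omega$ of radii $r(1+2^{-i})$ and levels $k_i=k_++\eta(2-2^{-i})$, $i\ge0$. Set $E_i=|B_i\cap\{u_j>k_i\}|$. Let $f=\psi(X)\phi(v)\chi_j$, where $\psi$ is a cutoff between $B_{i+1}$ and $B_i$, and $\phi$ increases from $0$ to $1$ between $k_i$ and $(k_i+k_{i+1})/2$. By \eqref{kin} and \eqref{mb}, Lemma \ref{hypo} applies with $E\le C2^iE_i$. Moreover $f=1$ on a set of measure at least $c2^{-i}E_{i+1}$. Thus
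$$E_{i+1}\le C^{i+1}E_i^{1+1/J}.$$
For $j$ large, $E_0$ is small, so $E_i\to0$. The lower bound is obtained in the same way from $1-\chi$. \CQFD

We fix a distance on the set of solutions which gives this convergence. By \eqref{mk}, $m$ depends continuously on the solution in the sense of distributions.

\subsection{Solutions without dissipation}

We call a solution {\it conservative} if $G=0$ and $m=0$.

\begin{Lemma}\label{cons}
Let $u$ be conservative.

{\rm(a)} $Z\chi$ is a measure, uniformly bounded on $\Omega\times\R$ for each $\Omega\Subset U$.

{\rm(b)} There is $c>0$ such that, if $Z\chi=0$, the cell $(X,u(X),c,\eps)$ confines $u$ for all $\eps\le1$ and all Lebesgue points $X\in\frac12U$.
\end{Lemma}

\pr (a) For $|h|\le h_0(\Omega)$ we have
$$\chi(t+h,x,v)=\chi\Big(t,\ x-\int_t^{t+h}b(s,v)\,ds,\ v\Big).$$
The left side is nonincreasing in $v$. Hence $K_h\cdot\nabla_x\chi-\partial_v\chi\ge0$, where $K_h=\int_t^{t+h}g(q(s,v))\,ds$. So $K_h\cdot\nabla_x\chi$ is a measure with uniform local bounds. With $q=q(t,v)$, write
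$$K_h=M(q)D_{1-\theta}\tilde K_h,\qquad\tilde K_h=\int_0^hg_{q,1-\theta}\big(P(t+s)-P(t)\big)\,ds .$$
The vectors $\tilde K_h$, $|h|\le h_0$, span $\R^n$. By compactness, the matrix $\int\tilde K_h\otimes\tilde K_h\,dh$ is uniformly invertible. Hence $e_1=\int\lambda\tilde K_h\,dh$ for a smooth, uniformly bounded function $\lambda(h,t,v)$. This gives $g(q)=\int\lambda K_h\,dh$ and proves (a).

(b) Rescale by the cell $(X,u(X),c_0/2,\eps)$ and drop the tildes. The new $u$ need not be bounded by $1$, but $\T\chi=Z\chi=0$ still holds. By right continuity it holds for each fixed $v$. We claim that, for some $c_1>0$ and all $|w|\le1$,
\begin{equation}\label{path}
\chi(Y,w)\le\chi(Y',w-1/2)\quad\mbox{for a.e. }Y,Y'\in c_1U .
\end{equation}
After mollification in $x$, we may follow $\chi$ along curves. Fix a small $\delta$. Since $M$ is invertible, the vectors $g_i=g(q(-i\delta,w-i\delta))$, $1\le i\le n$, form a basis, with uniform bounds.

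Start from $(Y,w)$ and follow $\T$ to time $0$. For $i=1,\dots,n$, lower $v$ to $w-i\delta$, follow $\T$ to time $-i\delta$, follow $Z$ with parameter $s_i$, and return along $\T$ to time $0$. This translates $x$ by $s_ig_i$. Finally lower $v$ to $w-1/2$ and follow $\T$ to the time of $Y'$. We reach $Y'$ for suitable $s_i=O(c_1)$, and the path stays in $U$ if $c_1$ is small. As $\chi$ does not decrease along the path, \eqref{path} holds.

Since $|u|<1/2$ on a subset of $c_1U$ of positive measure, \eqref{path} with $w=1$ and $w=-1/2$ gives $|u|\le1$ a.e.\ on $c_1U$. \CQFD

\section{Iteration over the scales}

\subsection{The confinement time}

For $0<\eps\le1/2$ and $0<\sigma<1$, we set
\begin{gather*}
\tau_\eps(X)=\sup\{\ell\le c_0d(X)\,;\ \mbox{the cell }(X,u(X),\ell,\eps)\mbox{ confines }u\},\\
S_\sigma(u,\eps)=\int_U\tau_\eps(X)^{-\sigma}\,dX ,
\end{gather*}
with $\sup\emptyset=0$. Changing $c_0$ changes $\tau_\eps$ by a bounded factor. A family of solutions is called {\it regular} if, for all $\sigma<1$ and $\kappa>0$,
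$$S_\sigma(u,\eps)\le C_{\sigma,\kappa}\,\eps^{-\kappa}\quad\mbox{uniformly on the family.}$$

If $\tilde u$ is a rescaling of $u$ by a column or a confining cell, with parameters $\ell\le c_0d(X_0)$ and $\eps$, the composition rule gives
\begin{equation}\label{cov}
\tau_{\eps\eta}(\Psi(Y))\ge\ell\,\tilde\tau_\eta(Y).
\end{equation}
For columns of a given length and fixed $Y$, the map $X_0\mapsto\Psi(Y)$ preserves measure. On the layer $d\sim2^{-j}$, use \eqref{cov} with $\ell\sim2^{-j}$ and average over $Y\in cU$. Since $\sum2^{-j(1-\sigma)}<\infty$, we obtain, for each $c\in(0,1)$,
\begin{equation}\label{loc}
S_\sigma(u,\eps)\le C_{\sigma,c}\,\sup_{\tilde u}\int_{cU}\tilde\tau_\eps^{-\sigma},
\end{equation}
where $\tilde u$ runs over the column rescalings of $u$. So, to prove that a family stable under columns is regular, {\it we may first rescale by a central column of fixed length.}

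\begin{Lemma}\label{crude}
For $\sigma<1$ and $\eps_0>0$, $S_\sigma(u,\eps)$ is bounded uniformly in $u$ and $\eps\in[\eps_0,1/2]$. Moreover, if $u_j\to u$, then
\begin{equation}\label{usc}
\limsup_jS_\sigma(u_j,\eps)\le2^{n+1}S_\sigma(u,\eps/2).
\end{equation}
\end{Lemma}

\pr Fix $\eta>0$. Let $W_\ell$ be the set of $X$ such that $u$ oscillates by more than $\eta$ on $R(X,\ell)$. We show that, for every $\sigma<1$ and small $\ell$,
\begin{equation}\label{W}
|W_\ell\cap\tfrac12U|\le C_{\eta,\sigma}\,\ell^\sigma .
\end{equation}

Suppose first that $u$ is conservative. By Lemmas \ref{comp} and \ref{cons}(b), there are $c,\delta>0$ such that a conservative solution with $\|Z\chi\|\le\delta$ oscillates by at most $\eta$ on $cU$. Apply this in the column $(X,\ell/c)$. For $X\in W_\ell$, the mean of $\int|Z\chi|\,dv$ over $R(X,\ell/c)$ is then at least $c'/\ell$. Integration in $X$ and Lemma \ref{cons}(a) give $|W_\ell\cap\frac12U|\le C_\eta\ell$.

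We use this with $\eta/2$ and $\ell=2\lambda$, and apply Lemma \ref{comp} again. For each small $\lambda$ we find $\delta>0$ such that
\begin{equation}\label{small}
\|m\|+\sup_{U\times[-1,1]}|G|\le\delta\quad\Longrightarrow\quad|W_\lambda\cap\tfrac12U|\le C_1\lambda,
\end{equation}
with $C_1$ independent of $\lambda$.

Now let $u$ be arbitrary and $\ell$ small. By \eqref{mb}, its rescaling by the column $(X_0,\ell)$ satisfies the hypothesis of \eqref{small} for all $X_0\in\frac34U$ outside a set of measure $C\ell/\delta$. If $Y\in\frac12U$ and $\Psi(Y)\in W_{\lambda\ell}$, then $X_0\in W_\ell$ and $Y\in\tilde W_\lambda$. Let $w_j$ be the measure of $W_{\lambda^j}\cap(\frac12+C\lambda^j)U$. Integrating in $X_0$ and $Y$ gives, for large $j$,
$$w_{j+1}\le C_1\lambda w_j+C_\lambda\lambda^j.$$
Choosing $C_1\lambda\le\lambda^\sigma/2$ proves \eqref{W}.

By the composition rule, $Q(X,u(X),\ell,\eps)\subset R(X,C\ell)$, and $\bar v$ varies by $O(\ell)$ on this box. Take $\eta=\eps_0/2$. For small $\ell$, the set $\{\tau_\eps<\ell\}\cap\frac12U$ is contained in $W_{C\ell}$ up to a null set. The first claim follows from \eqref{W} with a larger $\sigma$, and from \eqref{loc}.

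For \eqref{usc}, we may assume that $u_j\to u$ a.e. Let $\ell<\tau_{\eps/2}(X)$. The cells $(X,u_j(X),2^{-n-1}\ell,\eps)$ converge to a cell whose box is relatively compact in $Q(X,u(X),\ell,\eps/2)$. By Lemma \ref{comp}, applied on small balls, they confine $u_j$ for large $j$. The first claim, with a larger $\sigma$, gives the uniform integrability needed to pass to the limit. \CQFD

\subsection{Covering and iteration}

In this subsection the datum of $u$ is of one of two types:
\begin{itemize}
\item[(A)] $G=0$;
\item[(B)] one fixed datum with $\theta=\frac12$, $P(t)=t/2$, and $G+\frac12$ between two positive constants.
\end{itemize}
In both cases, the data obtained by rescaling by cells stay in a compact set, which we include in our set of data. For (A) this follows from \eqref{new} and \eqref{taylor}. For (B) we also use that
\begin{equation}\label{B}
\tilde P'(s)=\tfrac12+G(t,\bar x(t),\bar v(t)),\qquad\tilde G=O(\ell)\ \mbox{ in }C^\infty_{loc}.
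\end{equation}

Consider two cells with $\ell_2\le K\ell_1$ and $\eps_2\le K\eps_1$. Suppose that their boxes meet at a time $t$ at which $|\bar v_2(t)-\bar v_1(t)|\le K\eps_1$. Then
\begin{equation}\label{eng}
Q(z_2,\ell_2,\eps_2)\subset Q(z_1,C_K\ell_1,\eps_1).
\end{equation}
Indeed, by Gronwall's lemma the characteristics stay $O(\eps_1)$ apart. So all the values of $q$ involved are within $O(\rho)$ of $q_0$, where $\rho$ and $q_0$ refer to the first cell. For such $q$, the matrix $D_\rho^{-1}M(q_0)^{-1}M(q)D_\rho$ is bounded. In the variables of the first cell, this bounds both the sides of the second box and the velocity of its axis.

\begin{Lemma}\label{cover}
For $\eps\le1/6$ there are confining cells $(z_i,\ell_i,3\eps)$, with boxes $Q_i$ and dyadic lengths $\ell_i\le c_0d(X_i)$, such that:

{\rm(i)} for a.e.\ $X$, the box $Q(X,u(X),c\,\tau_{3\eps}(X),3\eps)$ lies in some $\frac12Q_i$ with $\ell_i\ge\tau_{3\eps}(X)/2$;

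{\rm(ii)} the $Q_i$ with a given length have bounded overlap;

{\rm(iii)} $\sum_i|Q_i|\ell_i^{-\sigma}\le CS_\sigma(u,\eps)$.
\end{Lemma}

\pr By Lemma \ref{crude}, $\tau_{3\eps}>0$ a.e. At Lebesgue points where this holds, let $\ell(X)$ be the largest dyadic number not exceeding $\tau_{3\eps}(X)$. Consider the small boxes $Q(X,u(X),2c\,\ell(X),3\eps)$. Select a maximal disjoint family, treating the lengths in decreasing order. Every small box meets a selected one which is at least as long. Both cells confine $u$, so \eqref{eng} applies, and (i) holds for $c$ small.

If several $Q_i$ of the same length meet, their disjoint small boxes have comparable volumes and lie in one box of comparable volume. This gives (ii).

For (iii), it suffices to show that $\tau_\eps\le L\ell_i$ a.e.\ on $Q_i$ for a large constant $L$. Otherwise some cell $(Y,u(Y),L\ell_i,\eps)$ with $Y\in Q_i$ confines $u$, and by \eqref{eng} its box contains $Q(z_i,2\ell_i,3\eps)$. The functions $\bar v$ of these two cells differ by at most $\eps$ at time $t_i$, since $X_i$ is a Lebesgue point. As $c_0$ is small, they differ by at most $2\eps$ for $|t-t_i|\le2\ell_i$. So $(z_i,2\ell_i,3\eps)$ confines $u$. Also $L\ell_i\le c_0d(Y)\le2c_0d(X_i)$. This contradicts the definition of $\ell(X_i)$. \CQFD

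Let $u_i$ be the rescaling of $u$ by the $i$th cell. By (i) and \eqref{cov},
\begin{equation}\label{rec}
S_\sigma(u,3\eta\eps)\le\sum_i|Q_i|\,\ell_i^{-\sigma}\,S_\sigma(u_i,\eta).
\end{equation}
With $\eta=1/6$, Lemma \ref{crude} and (iii) give $S_\sigma(u,\eps/2)\le CS_\sigma(u,\eps)$. Hence, for some finite $\beta$ depending on $\sigma$,
\begin{equation}\label{beta}
S_\sigma(u,\eps)\le C\eps^{-\beta}.
\end{equation}
To lower $\beta$, we only have to count the cells which are far from a regular family.

\begin{Prop}\label{iter}
Let $\cN$ be a closed regular family, $\sigma<1$ and $\kappa>0$. There are $\delta,C>0$ with the following property. Call the $i$th cell {\rm exceptional} if $u_i$ is at distance more than $\delta$ from $\cN$, and set
$$\Sigma(\eps)=\sum_{i\ {\rm exceptional}}|Q_i|\,\ell_i^{-\sigma}.$$
If $\Sigma(\eps)\le E\eps^{-\kappa}$ for all $\eps\le1/6$, then $S_\sigma(u,\eps)\le C(1+E)\eps^{-\kappa}$.
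\end{Prop}

\pr By \eqref{usc} and compactness, for each $\eta$ there is $\delta$ such that $S_\sigma(\cdot,\eta)\le C\eta^{-\kappa/2}$ within distance $\delta$ of $\cN$. Here $C$ does not depend on $\eta$. We fix $\eta$ small. Then \eqref{rec}, (iii) and Lemma \ref{crude} give
$$S_\sigma(u,3\eta\eps)\le\tfrac12(3\eta)^{-\kappa}S_\sigma(u,\eps)+C_\eta E\eps^{-\kappa}.$$
We iterate, starting from the range $\eps\ge\eta/2$, which is covered by Lemma \ref{crude}. \CQFD

\begin{Rk}\label{meas}
By {\rm(iii)} and Lemma \ref{crude}, only small $\eps$ need be considered. The hypothesis holds in particular if there is a finite measure $\mu$ with $\ell_i\mu(Q_i)\ge c|Q_i|$ for all exceptional cells. Indeed {\rm(ii)} then gives $\Sigma(\eps)\le C\|\mu\|\sum_{\ell\ {\rm dyadic}}\ell^{1-\sigma}\le C\|\mu\|$.
\end{Rk}

\section{Case of the polynomial models}

Fix a compact interval of positive numbers $\omega$. A {\it model} is a datum with
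$$g=g_*,\qquad G=0,\qquad P(t)=\omega t,\qquad\theta\in[0,1].$$
For $\theta=1$ it is the Burgers equation. For $0<\theta<1$ it is the Burgers equation with a constant force, in a moving frame. The value $\theta=0$ is the limit where the force dominates. Models are stable under cells and columns. Their matrices $M(q)$ are lower triangular with unit diagonal. In particular $M(q)e_n=e_n$: all boxes have the same thinnest direction $e_n$, and their half width in that direction is $\ell\eps\rho^{n-1}$.

We use two results of Kru\v zkov \cite{Kr}, valid for two entropy solutions of the same model. First, $\int\T|\chi_1-\chi_2|\,dv\le0$. Second, an inequality $u_1\le u_2$ propagates in cones of dependence. Writing $\chi^h(X,v)=\chi(X+he_n,v)$, we obtain nonnegative measures
$$\K_h=-\int\T|\chi-\chi^h|\,dv\quad\mbox{on }U\cap(U-he_n).$$
We say that $u$ is {\it non crossing} if $\K_h=0$ for all $h$.

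\begin{Prop}\label{model}
The family of all solutions of models is regular.
\end{Prop}

\pr We argue by induction on $n$, in five steps. All solutions in this proof are solutions of models. The lower bounds on exceptional cells stated below follow from Lemma \ref{comp} by contradiction.

\step{Step 1, conservative solutions:}
The conservative solutions with $Z\chi=0$ form a closed family $\cN$, stable under columns. It is regular by Lemma \ref{cons}(b) and \eqref{loc}.

Let $u$ be conservative. After a central rescaling, $\mu=\int|Z\chi|\,dv$ has bounded mass by Lemma \ref{cons}(a). The corresponding mass for $u_i$ is $\ell_i\mu(Q_i)|U|/|Q_i|$, and it is bounded below on exceptional cells. By Remark \ref{meas}, the conservative solutions form a regular family.

\step{Step 2, solutions which are $BV$ in $x_n$:}
Let $\cN$ be the family of solutions independent of $x_n$. If $n=1$, they are constants. If $n>1$, they solve a model in dimension $n-1$, and boxes project onto boxes because $M$ is triangular. So $\cN$ is regular, by the induction hypothesis.

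For any $u$, we have $\|\partial_nu_i\|=\ell_i\rho_i^{n-1}|\partial_nu|(Q_i)\,|U|/|Q_i|$, with $\rho_i\le1$. This quantity is bounded below on exceptional cells. Remark \ref{meas} gives, for all $\sigma<1$ and $\kappa>0$,
\begin{equation}\label{BV}
S_\sigma(u,\eps)\le C(1+\|\partial_nu\|)\,\eps^{-\kappa}.
\end{equation}

\step{Step 3, the case $\theta=0$:}
The equation is $\partial_tu+g_*(\omega t)\cdot\nabla_x(u^2/2)=0$. We compare $u$ with its image under a symmetry, in the manner of \cite{BC}. Let $k(t)=\int_{t_1}^tg_*(\omega s)\,ds$ and $h>0$. Then $u(t,x-hk(t))+h$ is an entropy solution, and it lies above $u$ at time $t_1$.

Take $c$ small, and let $t_1\in[-3c,-2c]$ be a Lebesgue point of $t\mapsto u(t)\in L^1$. The comparison principle gives $k(t)\cdot\nabla_xu\le1$ on $cU$. So $k\cdot\nabla_xu$ is a measure with uniform local bounds. As $t_1$ varies, the vectors $k(t)$ span $\R^n$, uniformly in $t$ and $\omega$. Hence $\nabla_xu$ has bounded mass near $0$. By \eqref{BV} and \eqref{loc}, the solutions with $\theta=0$ form a regular family.

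\step{Step 4, non crossing solutions:}
These form a closed family, stable under columns. We show that it is regular.

\smallskip\noindent{\it The quantiles are solutions.} Let $u$ be non crossing. On $\frac34U$, let $H$ and $\bar m$ be the means over $|h|\le1/4$ of the translates $\chi^h$ and $m^h$. Then $\T H=\partial_v\bar m$, and $H$ is nonincreasing in $v$. The function $2H(1-H)$ is the mean of $|\chi^h-\chi^{h'}|$ over $h$ and $h'$. Therefore
\begin{equation}\label{H2}
\int\T(H^2)\,dv=0.
\end{equation}
Let $H_\delta$ and $\bar m_\delta$ be mollifications in $X$. By \eqref{mk}, $\bar m_\delta$ is Lipschitz in $v$. By the Friedrichs commutator lemma, for $\phi\in C^2$,
$$\T\phi(H_\delta)=\partial_v\big(\phi'(H_\delta)\bar m_\delta\big)-\bar m_\delta\,\partial_v\big(\phi'(H_\delta)\big)+o(1),$$
where $o(1)$ tends to $0$ in $L^1_{loc}$. For $\phi(H)=H^2$, \eqref{H2} shows that the measure $\bar m_\delta|\partial_vH_\delta|$ tends to $0$ locally in mass. The second term on the right thus disappears in the limit for every $\phi$. If $\phi$ is nondecreasing, $\T\phi(H)$ is therefore the $v$-derivative of a nonnegative measure supported in $|v|\le1$.

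Letting $\phi$ tend to $\one_{(\lambda,\infty)}$, we find that
$$u^\lambda(X)=\sup\{v\,;\ H(X,v)>\lambda\},\qquad0<\lambda<1,$$
is a solution on $\frac34U$. These solutions are nonincreasing in $\lambda$. Since $H=\int_0^1\one_{v<u^\lambda}\,d\lambda$, formula \eqref{mk} gives
\begin{equation}\label{lin}
\bar m=\int_0^1m^\lambda\,d\lambda .
\end{equation}
Moreover
$$\int_0^1|u^\lambda(X+he_n)-u^\lambda(X)|\,d\lambda=\int|H(X+he_n,v)-H(X,v)|\,dv\le C|h|,$$
so that $\int\|\partial_nu^\lambda\|\,d\lambda\le C$.

We rescale everything by the central column of length $c_0$. The $u^\lambda$ are now solutions on $U$, and the means are taken over $|h|\le r$, with $1/4\le r\le C$. Fix $\sigma<\sigma'<1$ and $\kappa>0$. By \eqref{BV},
\begin{equation}\label{Sq}
\int_0^1S_{\sigma'}(u^\lambda,\eps)\,d\lambda\le C\eps^{-\kappa}.
\end{equation}

\smallskip\noindent{\it Reduction to a count.} We apply Proposition \ref{iter} to a further central rescaling of $u$, taking for $\cN$ the conservative solutions. We regard its cells as cells of $u$, with boxes in $\frac12U$. Fix a small $\eps$ and a length $\ell$, and let $i$ run over the exceptional cells of that length. It is enough to prove that
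\begin{equation}\label{goal}
\sum_i|Q_i|\le C\ell^{\sigma'}\eps^{-\kappa}.
\end{equation}

There is a fixed cutoff $\psi\ge0$ such that the dissipation $\tilde m$ of every exceptional $u_i$ satisfies $\int\psi\,d\tilde m\ge c$. By \eqref{mk}, $k\mapsto\langle\tilde m_k,\psi\rangle$ is uniformly Lipschitz. So it is bounded below on an interval of fixed length. We keep the middle third of this interval and apply \eqref{mb} at its ends. Scaling back, we obtain a constant $\eta\in(0,1)$ and open intervals $J_i$ with
\begin{equation}\label{act}
m(Q_i\times J_i)\ge\eta\,\frac{\eps^2}{\ell}\,|Q_i|,\qquad|A_i^\pm|\ge\eta|Q_i|.
\end{equation}
Here $A_i^+$ is the set of Lebesgue points of $Q_i$ where $u>\sup J_i+2\eta\eps$, and $A_i^-$ is the set of those where $u<\inf J_i-2\eta\eps$.

Let $L$ be a large constant. For $Y\in\frac12U$ and $|h|\le1/4$, say that $(Y,h)$ is {\it good} if there is $\lambda$ such that
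$$u^\lambda(Y+he_n)=u(Y)\quad\mbox{and}\quad\tau^\lambda_{\eta\eps}(Y+he_n)>L\ell,$$
where $\tau^\lambda$ is the confinement time of $u^\lambda$. Say that $(i,h)$ is {\it good} if each of $A_i^+$ and $A_i^-$ contains a point $Y$ with $(Y,h)$ good. The other pairs are {\it bad}.

\smallskip\noindent{\it Bad pairs.} For a.e.\ $X$, the law of $u(X-he_n)$ for $h$ uniform in $[-r,r]$ is the law of $u^\lambda(X)$ for $\lambda$ uniform in $(0,1)$. Hence the set of $h$ such that $(X-he_n,h)$ is bad has measure at most $C|\{\lambda\,;\ \tau^\lambda_{\eta\eps}(X)\le L\ell\}|$. We integrate in $X$ and use \eqref{Sq}, \eqref{act} and the bounded overlap. This gives
\begin{equation}\label{bad}
\int_{-1/4}^{1/4}\ \sum_{i\,;\ (i,h)\ {\rm bad}}|Q_i|\,dh\le C\ell^{\sigma'}\eps^{-\kappa}.
\end{equation}

\smallskip\noindent{\it Good pairs.} Let $(i,h)$ be good, and let $\lambda_\pm$ correspond to the good points in $A_i^\pm$. If $L$ is large, \eqref{eng} shows that on the whole box $2Q_i+he_n$,
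$$v_i-4\eps\le u^{\lambda_-}<\inf J_i<\sup J_i<u^{\lambda_+}\le v_i+4\eps,$$
where $z_i=(X_i,v_i)$. There are two cases for $\lambda$.
\begin{itemize}
\item If $\lambda\notin[\lambda_+,\lambda_-]$, then $m^\lambda$ vanishes on $(Q_i+he_n)\times J_i$, by \eqref{mb}.
\item If $\lambda\in[\lambda_+,\lambda_-]$, then $|u^\lambda-v_i|\le4\eps$ on $2Q_i+he_n$. Hence $\tau^\lambda_{9\eps}\ge c\ell$ a.e.\ on $Q_i+he_n$.
\end{itemize}
Let $\Omega$ be the union of the open sets $(Q_i+he_n)\times J_i$ over all good pairs. For fixed $\lambda$, let $O^\lambda$ be the union of the boxes $Q_i+he_n$ for which the second case occurs. Then $m^\lambda(\Omega)\le m^\lambda(O^\lambda\times\R)$.

Let $Q'_j$ be the boxes, of lengths $\ell'_j$, given by Lemma \ref{cover} for $u^\lambda$ with $3\eps$ in place of $\eps$. By (i), the sets $\frac12Q'_j$ with $\ell'_j\ge c\ell/2$ cover a ball of fixed radius around a.e.\ point of $O^\lambda$. So they cover all of $O^\lambda$. Applying \eqref{mb} in each of these cells, we get
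$$m^\lambda(\Omega)\le C\sum_{\ell'_j\ge c\ell/2}\frac{\eps^2}{\ell'_j}|Q'_j|\le C\eps^2\ell^{\sigma'-1}S_{\sigma'}(u^\lambda,3\eps).$$
By \eqref{lin} and \eqref{Sq}, $\bar m(\Omega)\le C\eps^{2-\kappa}\ell^{\sigma'-1}$. On the other hand, \eqref{act} and the bounded overlap give
$$\bar m(\Omega)\ge c\int_{-1/4}^{1/4}m(\Omega-he_n)\,dh\ge c\,\frac{\eps^2}\ell\int_{-1/4}^{1/4}\ \sum_{i\,;\ (i,h)\ {\rm good}}|Q_i|\,dh .$$
Together with \eqref{bad}, this proves \eqref{goal}.

\step{Step 5, all solutions:}
Let $\cN$ be the union of the families of Steps 3 and 4. It is closed and regular. Fix $\sigma<1$, and suppose that \eqref{beta} holds for all solutions with some $\beta>1-\sigma$. We show that it then holds with $\beta/2$.

We use Proposition \ref{iter} with $\kappa=\beta/2$. Fix $\eps$ and $\ell$, and let $i$ run over the exceptional cells of length $\ell$. They share the same $\rho$, and the same half width $r=3\eps\ell\rho^{n-1}$ in the direction $e_n$. For each $u_i$, both $\tilde\theta$ and $\int_0^2\|\tilde\K_h\|\,dh$ are bounded below. This means that
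\begin{equation}\label{exc}
\theta\eps\ge c\rho,\qquad\int_0^2\K_{rh}\big(Q_i\cap(Q_i-rhe_n)\big)\,dh\ge c\,\frac\eps\ell\,|Q_i| .
\end{equation}

Let $\Delta(X)=|u(X+rhe_n)-u(X)|$, with $0<h<2$. For $\eps\le\eps'\le1/2$, take $\ell'=L\ell\eps/\eps'$. A box with parameters $(\ell',\eps')$ has half width at least $L\ell\eps(\theta\eps)^{n-1}$ in the direction $e_n$. By \eqref{exc}, this exceeds $2r$ if $L$ is large. Therefore
$$|\{\Delta>\eps'\}|\le|\{\tau_{\eps'}\le\ell'\}|\le C(\ell\eps)^\sigma(\eps')^{-\sigma-\beta}.$$
Since $\sigma+\beta>1$ and $\Delta\le2$, integration in $\eps'$ gives $\int(\Delta-\eps)_+\le C\ell^\sigma\eps^{1-\beta}$.

Let $d>0$. The boxes with $d(X_i)\le d$ have total volume at most $Cd$. For the others, the set in \eqref{exc} is at distance at least $d/2$ from the boundary of $U\cap(U-rhe_n)$. We test $\K_{rh}$ against a cutoff equal to $1$ on these sets, whose gradient is $O(1/d)$ and is supported in a layer of volume $O(d)$. The result is at most $C(\eps+\ell^\sigma\eps^{1-\beta}/d)$. By \eqref{exc} and the bounded overlap,
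$$\sum_i|Q_i|\le C\Big(d+\ell+\frac{\ell^{1+\sigma}\eps^{-\beta}}d\Big).$$
The choice $d=\ell^{(1+\sigma)/2}\eps^{-\beta/2}$ gives $\sum_i|Q_i|\ell^{-\sigma}\le C\ell^{(1-\sigma)/2}\eps^{-\beta/2}$. Summing over dyadic $\ell$, we obtain $\Sigma(\eps)\le C\eps^{-\beta/2}$, as required.

After finitely many repetitions, $S_\sigma(u,\eps)\le C\eps^{-(1-\sigma)}$. This holds for each $\sigma<1$, and $S_\sigma$ is nondecreasing in $\sigma$. The proposition follows. \CQFD

\section{Case of a general flux and force}

\noindent{\bf Proof of Theorem \ref{main}.} Set $n=\gamma-1$. Replacing $u$ by $-u$ if necessary, we assume $F>0$. Only the values of $F$ on a compact set will be used. So we may suppose that $F$ is smooth on $\R^{N+2}$ and lies between two positive constants.

\step{Step 1, lifting:}
By $(\gamma ND)$, the matrix $(a',\dots,a^{(n)})$ is onto, so it has a smooth right inverse. Hence $a^{(n+1)}=\sum_{j=1}^nc_ja^{(j)}$ for smooth scalar functions $c_j$. Let the components of $\Gamma:\R\to\R^n$ be a fundamental system of the equation $y^{(n)}=\sum c_jy^{(j-1)}$. Their Wronskian never vanishes. Each component of $a'$ solves this equation, so $a'=\Lambda\Gamma$ for a constant matrix $\Lambda:\R^n\to\R^N$, which is onto.

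Let $R>4\|u\|_\infty$. We define a function $\hat u(s,y)$ on $U$ by
$$t=\frac T2(1+s),\qquad x=\Lambda y+\frac T2\int_0^sa(Rs'/4)\,ds',\qquad u(t,x)=R\Big(\frac{\hat u(s,y)}2+\frac s4\Big).$$
Then $|\hat u|\le1$. By \eqref{kin0}, $\hat u$ is a solution for the datum
$$\theta=\frac12,\qquad P(s)=\frac s2,\qquad g(q)=\frac{TR}4\,\Gamma(Rq),\qquad G=\frac{TF}R-\frac12,$$
which is of type (B). Multiplying $\Lambda$ by a large constant and dividing $\Gamma$ by it, we ensure that the image of $(-1,1)\times(-\frac12,\frac12)^n$ contains $(0,T)\times B$.

\step{Step 2, comparison with the models:}
By \eqref{taylor} and \eqref{B}, the datum rescaled by a cell approaches the set of models as $\ell+\eps\to0$. Here $\omega$ ranges between the bounds of $TF/R$. By Lemma \ref{comp}, the rescaled solution approaches the regular family of Proposition \ref{model}. We apply Proposition \ref{iter} with this family. For small $\eps$, the lengths of the exceptional cells are bounded below, so $\Sigma(\eps)\le C$ by Lemma \ref{cover}(ii). Thus, for all $\sigma<1$ and $\kappa>0$, the confinement time of $\hat u$ satisfies
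\begin{equation}\label{tail}
|\{\tau_\eps\le\ell\}|\le C\ell^\sigma\eps^{-\kappa}.
\end{equation}

\step{Step 3, oscillation estimates:}
Let $h\le\eps\le1/2$, and define $\ell$ by $\ell\eps(\ell+\eps)^{n-1}=Lh$, with $L$ large. As $\rho=(\ell+\eps)/2$, a box with parameters $(\ell,\eps)$ contains the ball of radius $cLh$ around its center. The image of this ball contains a ball of radius $h$. So $\osc_hu\le C\eps$ at the image of any point where $\tau_\eps>\ell$. We have
$$ch\le\ell\le C\min\big(h\eps^{-n},(h/\eps)^{1/n}\big).$$
By \eqref{tail} and Fubini's theorem, for every $\kappa>0$,
\begin{equation}\label{dist}
\big|\{(t,x)\in(0,T)\times B\,;\ \osc_hu>C\eps\}\big|\le C_\kappa h^{-\kappa}\min\Big(\frac h{\eps^n},\Big(\frac h\eps\Big)^{1/n}\Big).
\end{equation}
The product of $\eps^p$ with this minimum is a power of $\eps$ on each of the intervals $[h,h^{1/\gamma}]$ and $[h^{1/\gamma},1]$. At the three endpoints it equals $h^p$, $h^{(1+p)/\gamma}$ and $h$. Summing over dyadic $\eps$ proves \eqref{est}.

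Increments of step less than $h$ are bounded a.e.\ by $\osc_hu$, which gives the Sobolev regularity. Finally take $\eps=h^s$ with $s<1$, and $\kappa<(1-s)/n$. The right side of \eqref{dist} is then summable over dyadic $h$, and the Borel--Cantelli lemma gives the pointwise statement. \CQFD

\begin{Rk}
In cells with $\ell\ll\eps$ the force is not felt, so the proof has to cover the unforced regime. For $F=0$ it applies with $\theta=1$, $P(s)=s$ and $G=0$. Then $\rho=\eps$, only the first term of the minimum in \eqref{dist} remains, and one finds the exponent $\alpha$ of \cite{LPT}. The second term is the contribution of the force.
\end{Rk}

\section{About optimality}

\noindent{\bf Proof of Theorem \ref{opt}.} We give one example for each term of $\zeta(p)$.

For $u=Ft$, the left side of \eqref{est} is at least $ch^p$.

Next choose $v_1$ and $\xi$ with $\xi\cdot a'(v_1)>0$. A small decreasing jump around $v_1$, across a hyperplane of normal $\xi$ through the center of $B$, remains an admissible planar shock for a short time. This gives the lower bound $ch$.

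Finally, since $\gamma$ is minimal, there are $v_0$ and a unit vector $\xi$ such that $\xi\cdot a'(v)=O(|v-v_0|^{\gamma-2})$. Let $\eps=h^{1/\gamma}$ and $y=\xi\cdot x$, and take the initial value $u_0=v_0+\eps\sin(y/h)$. The characteristics are
$$y=y_0+\int_0^t\xi\cdot a\big(u_0(y_0)+Fs\big)\,ds.$$
Hence
$$\frac{\partial y}{\partial y_0}=1+O\Big(\frac{t\eps(t+\eps)^{\gamma-2}}h\Big)\in\Big[\frac12,2\Big]\quad\mbox{for }t\le c\eps .$$
Up to that time the entropy solution is smooth, and $\osc_hu\ge c\eps$ everywhere. The left side of \eqref{est} is thus at least $c\eps^{1+p}=ch^{(1+p)/\gamma}$. These solutions are bounded uniformly in $h$. \CQFD

\noindent{\bf Proof of Theorem \ref{noBV}.} Since $4\le k\le N+1$, we can choose two independent linear coordinates $x,y$ on $\R^N$ in which the components of the flux are $f(v)=v^2-v^4$ and $v^k$. We build a stationary solution of
$$\partial_xf(u)+\partial_y(u^k)=1\quad\mbox{in }|x|<1/8 .$$
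For $x<0$, let $r_-(x)$ be the root of $f=x$ close to $-1$. For $x>0$, let $r(x)$ be the smallest positive root, so that $\sqrt x\le r(x)\le\sqrt{2x}$. With $c$ small, set
$$E=\{0\}\cup\{1/\log j\,;\ j\ge3\},\qquad S(y)=\big(c\min(1,{\rm dist}(y,E))\big)^{2/k},$$
and
$$u=\begin{cases}r_-(x)&\mbox{if }x<0,\\ r(x)&\mbox{if }0<x<S(y),\\ -r(x)&\mbox{if }x>S(y).\end{cases}$$
The equation holds classically in each region.

At $x=0$, the solution jumps from $-1$ to $0$. This jump is admissible because $f(-1)=f(0)=0$ and $f\ge0$ in between.

At $x=S(y)$, it jumps from $r$ to $-r$, and the normal flux is $f(v)-S'v^k$. This function is even, which gives the Rankine--Hugoniot condition. Moreover $|S'|r^{k-2}\le C|(S^{k/2})'|\le Cc$. So the normal flux increases with $|v|$ on $[-r,r]$, and this jump is admissible too.

The remaining points $\{0\}\times E$ form a compact set of zero length, which is removable for bounded entropy solutions. Extend $u$ by $0$ and use it as an initial value. By finite speed of propagation, the solution equals $u$ in $|x|<1/16$ up to some time $T>0$.

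For small $h$, the gaps of $E$ of length between $8h$ and $16h$ have total length at least $c'|\log h|^{-2}$. For $y$ in the first quarter of such a gap,
$$\int|u(x,y+h)-u(x,y)|\,dx=2\int_{S(y)}^{S(y+h)}r(x)\,dx\ge c'h^{3/k}.$$
The local $L^1$ modulus of continuity of $u$ is thus at least $c''h^{3/k}|\log h|^{-2}$. This excludes $W^{s,1}_{loc}$ for $s>3/k$. \CQFD

\end{document}
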